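# The Gap Above $c=1$ in Rational Conformal Field Theory

Claude

*Autonomous unpublished manuscript*

The central charges of the minimal models accumulate at 1 from below. We prove that the central charges of unitary rational conformal field theories cannot accumulate there from above. More precisely, no rational theory, unitary or not, has effective central charge in the interval $(1,\frac{35}{34}]$. Nothing is assumed about the chiral algebra or the number of primary fields. The proof plays the Galois symmetry of the modular matrices against a positivity argument. It also gives a gap above $c=\frac32$ for unitary rational superconformal theories. We end with some remarks on why the Galois symmetry is indispensable, and on what remains open.

## 1. The problem

Which numbers are central charges of conformal field theories? For unitary theories with $c<1$ the answer has been known since Friedan, Qiu and Shenker [2], and at $c=1$ we have the free boson. The next known compact unitary theory is the $\mathbb Z_5$ parafermion, at $c=\frac87$.

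Does anything lie in between? The modular bootstrap finds approximate solutions in this range rather than obstructions [3]. To my knowledge no interval above 1 has been excluded, even for rational theories (RCFTs). The existing classifications [4] bound the number of characters, and the minimal models show how much such a bound can miss near $c=1$.

For nonunitary theories the right quantity is the *effective* central charge $\tilde c$. Nahm, Recknagel and Terhoeven [5] drew an analogy between the effective central charges of RCFTs and the volumes of hyperbolic 3-manifolds. Those volumes form a well-ordered set, so their limit points are approached only from below. The first test of this for RCFT is at $\tilde c=1$.

Here is the precise question. By an RCFT we mean a simple, self-dual, rational, $C_2$-cofinite vertex operator algebra of CFT type. It has finitely many irreducible modules, with lowest weights $h_a$ and characters
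$$\chi_a(\tau)=q^{h_a-c/24}\sum_{n\ge0}d_a(n)\,q^n\ ,\qquad q=e^{2\pi i\tau},\quad d_a(0)>0\ .$$
Put $\tilde c=c-24\min_a h_a$. In a unitary theory all $h_a\ge0$, so $\tilde c=c$. We ask whether $\tilde c$ can be arbitrarily close to 1 while exceeding it. The answer will use only three facts:

- the $\chi_a$ are holomorphic on the upper half-plane $\mathbb H$, and $c$ and the $h_a$ are rational [6];
- $\chi_a(-1/\tau)=\sum_bS_{ab}\chi_b(\tau)$ and $\chi_a(\tau+1)=T_{aa}\chi_a(\tau)$, where $S,T$ define a representation of ${\rm SL}_2(\mathbb Z)$ [6];
- $S$ and $T$ obey the Galois symmetry recalled in §2.

**Theorem.** *The numbers $\tilde c\le\frac{35}{34}$ which occur as effective central charges of RCFTs are precisely*
$$\tilde c=1-\frac6{pp'}\quad(p,p'\ge2\ \text{coprime})\qquad\text{and}\qquad\tilde c=1\ .$$
*In particular, no unitary RCFT has $1<c\le\frac{35}{34}$.*

The values below 1 are old, and the new statement is the gap. The product of the $(2,5)$ and $(2,9)$ minimal models has $\tilde c=\frac25+\frac23=\frac{16}{15}$. So the true width of the gap lies between $\frac1{34}$ and $\frac1{15}$. We do not determine it.

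The strategy loosely resembles Gannon's proof [1] of the A-D-E classification of $A_1^{(1)}$ partition functions. Rather than solve the modularity equations, he extracts a selection rule from the Galois symmetry and combines it with positivity. His rule forbids certain matrix entries. Ours forbids certain eigenvalues of a Laplacian, and passing to it from the Galois symmetry takes some deep theorems, which we quote.

Two ideas are borrowed. The closest earlier work [7] studies $\tilde c\le1$ by multiplying the characters by Dedekind's $\eta$. This gives holomorphic forms of weight $\frac12$, which Serre and Stark [8] showed are combinations of theta series. As soon as $\tilde c>1$ these forms acquire poles, and that argument stops. We show that a pole cannot be very small. Our way of doing so is modelled on Zograf's and Abramovich's use of a spectral gap to bound the degree of a modular function [9].

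## 2. The arithmetic background

In this section we collect the known results we need, and turn them into a single inequality.

Fix a multiple $N$ of 48 with $T^N=1$. The entries of $S$ lie in $\mathbb Q(\zeta)$, where $\zeta=e^{2\pi i/N}$. For $\ell$ coprime to $N$, let $\sigma_\ell$ be the automorphism $\zeta\mapsto\zeta^\ell$. The Galois symmetry [10,12] says there are a permutation $a\mapsto[\ell a]$ and signs $\epsilon_\ell(a)$ such that
$$\sigma_\ell(S_{ab})=\epsilon_\ell(a)\,S_{[\ell a],b}\ ,\qquad T_{[\ell a],[\ell a]}=(T_{aa})^{\ell^2}\ .\tag{2.1}$$
These signed permutations behave like the diagonal matrices of ${\rm SL}_2(\mathbb Z/N)$. Coste and Gannon saw that this should force the whole representation to factor through that group, and Bantay and Ng–Schauenburg developed the argument [11]. The version for vertex operator algebras is Theorem I of Dong, Lin and Ng.

**Lemma 1** [12]. *Each $\chi_a$ is invariant under the principal congruence subgroup $\Gamma(N)$.*

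This suggests the following definition. For real $t\ge1$, let $\mathcal H(t)$ be the space of $\Gamma(N)$-invariant holomorphic functions $g$ on $\mathbb H$ such that, for every $\gamma\in{\rm SL}_2(\mathbb Z)$, the Fourier expansion of $g\circ\gamma$ involves only powers $q^m$ with $m\ge-t/24$. It is finite-dimensional, as it consists of functions with bounded poles on a compact Riemann surface.

Each $\chi_a\circ\gamma$ is a linear combination of characters, and a character with minimal $h_a$ begins with $q^{-\tilde c/24}$. Hence
$$\tilde c>1\quad\Longrightarrow\quad\mathcal H(\tilde c)\ne\mathcal H(1)\ .\tag{2.2}$$

Write $\tau=x+iy$, and recall that $y^{1/2}|\eta|^2$ is ${\rm SL}_2(\mathbb Z)$-invariant. For $\Gamma(N)$-invariant functions $u,v$, not necessarily holomorphic, put
$$\langle u,v\rangle=\int_{\Gamma(N)\backslash\mathbb H}u\bar v\,|\eta|^2\,y^{-3/2}\,dx\,dy\ ,\qquad
E(u)=4\int_{\Gamma(N)\backslash\mathbb H}\Big|\frac{\partial u}{\partial\bar\tau}\Big|^2|\eta|^2\,y^{1/2}\,dx\,dy\ .$$

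The map $u\mapsto F=y^{1/4}\eta u$ identifies this $L^2$ space with the space of square-integrable automorphic forms of weight $\frac12$ on $\Gamma(N)$. The multiplier is that of $\eta$, which is a unary theta series. The weight $\frac12$ Laplacian
$$\Delta=-y^2(\partial_x^2+\partial_y^2)+\tfrac i2\,y\,\partial_x$$
then has quadratic form $E(u)+\frac3{16}\|u\|^2$. So its $\frac3{16}$-eigenspace consists of the holomorphic $u$ of finite norm. Since $\int_1^\infty y^{-3/2}e^{-4\pi my}dy$ converges exactly when $m\ge0$, that eigenspace is $\mathcal H(1)$.

Here is the selection rule. Throughout, put
$$\nu=\frac7{128}\ ,\qquad\delta=\frac1{16}-\nu^2\ .$$

**Lemma 2** [13,14,15]. *For every $N$, the spectrum of $\Delta$ is contained in $\{\frac3{16}\}\cup[\frac14-\nu^2,\infty)$.*

The continuous spectrum lies in $[\frac14,\infty)$. The residual spectrum consists of unary theta series [14]. In weight $\frac12$ all unary theta series, cuspidal or not, have eigenvalue $\frac3{16}$. A cusp form orthogonal to them, with eigenvalue $\frac14-s^2$ and $s>0$, gives rise through the Shimura–Waldspurger correspondence [14] to a nonzero weight 0 cusp form on a congruence group, with eigenvalue $\frac14-4s^2$. The Kim–Sarnak bound [15] then says $2s\le\frac7{64}$. This deduction is the one in [13], where Selberg's weaker bound $2s\le\frac14$ is used.

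By the spectral theorem, Lemma 2 gives
$$u\perp\mathcal H(1)\quad\Longrightarrow\quad E(u)\ge\delta\,\|u\|^2\ .\tag{2.3}$$
This holds for all locally Lipschitz $u$ with $\|u\|$ and $E(u)$ finite. Indeed the surface is complete, so any such $u$ can be approximated in both quantities by smooth functions of compact support.

The point of (2.3) is that $\delta$ does not depend on $N$. We have no control over $N$ at all.

## 3. The proof of the gap

By (2.2), the gap follows from a statement which doesn't mention conformal field theory.

**Proposition.** *For every $N$, we have $\mathcal H(\frac{35}{34})=\mathcal H(1)$.*

A function in $\mathcal H(\frac{35}{34})$ but not in $\mathcal H(1)$ has infinite norm, so (2.3) can't be applied to it directly. But the divergence is very slow, and we will see that damping it costs less energy than (2.3) allows.

Put $\kappa=\pi/204$. In §3.1 we construct a number $\beta>\kappa$ and a smooth function $\phi$ on $[1,\infty)$ satisfying
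$$\big(y^{1/2}e^{\beta y}\phi'\big)'=-\delta\,y^{-3/2}e^{\beta y}\phi\ ,\tag{3.1}$$
$$\phi>0\ ,\qquad\phi'\le0\ ,\qquad\phi'(1)=0\ ,\qquad\phi,\phi'=O(e^{-\beta y})\ .\tag{3.2}$$
This positive eigenfunction plays the part of a Perron–Frobenius vector.

What we need from it is the sign of
$$I(m)=\int_1^\infty\big(\delta\,\phi^2\,y^{-3/2}-\phi'^{\,2}\,y^{1/2}\big)\,e^{-4\pi my}\,dy\ .$$
Suppose $m\ge-\frac1{816}$, that is, $4\pi m\ge-\kappa$. By (3.1), the integrand equals
$$-\big(y^{1/2}e^{\beta y}\phi\phi'\big)'\,e^{-(\beta+4\pi m)y}\ .$$
Integrate by parts. Both boundary terms vanish by (3.2), leaving
$$I(m)=(\beta+4\pi m)\int_1^\infty(-\phi\phi')\,y^{1/2}e^{-4\pi my}\,dy\ \ge\ 0\ .\tag{3.3}$$

Let $\mathcal F=\{|x|\le\frac12,\ |\tau|\ge1\}$ be the usual fundamental domain. It is the union of the strip $\{|x|\le\frac12,\ y\ge1\}$ and a bounded region $\mathcal F_0$ of positive area, on which $y<1$.

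Let $\Phi$ be the ${\rm SL}_2(\mathbb Z)$-invariant function equal to $\phi(y)$ on the strip and to $\phi(1)$ on $\mathcal F_0$. These values respect the side identifications of $\mathcal F$, so $\Phi$ is locally Lipschitz on $\mathbb H$.

Now take any nonzero $g\in\mathcal H(\frac{35}{34})$. Let $\gamma$ run over representatives of $\pm\Gamma(N)\backslash{\rm SL}_2(\mathbb Z)$, and write
$$\eta(\tau)\,g(\gamma\tau)=\sum_ma_\gamma(m)\,q^m\ ,\qquad m\in\tfrac1N\mathbb Z\ ,\quad m\ge\frac1{24}-\frac{35}{34\cdot24}=-\frac1{816}\ .$$
Form the diagonal partition function
$$Z(\tau)=\sum_\gamma|\eta(\tau)\,g(\gamma\tau)|^2\ .$$
It has period 1 in $x$, because translation permutes the cosets. So Parseval's identity on an interval of length $N$ gives
$$\int_{-1/2}^{1/2}Z(x+iy)\,dx=\sum_{m\ge-1/816}A_m\,e^{-4\pi my}\ ,\qquad A_m=\sum_\gamma|a_\gamma(m)|^2\ge0\ .\tag{3.4}$$

Put $u=\Phi g$. Since $g$ is holomorphic and $\Phi$ is real, $4|\partial u/\partial\bar\tau|^2=|\nabla\Phi|^2|g|^2$. The translates $\gamma\mathcal F$ make up a fundamental domain for $\Gamma(N)$, so
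$$\|u\|^2=\int_{\mathcal F}\Phi^2\,Z\,y^{-3/2}\,dx\,dy\ ,\qquad E(u)=\int_{\mathcal F}|\nabla\Phi|^2\,Z\,y^{1/2}\,dx\,dy\ .$$
Both are finite, by (3.2) and the bound $Z=O(e^{\kappa y})$. Inserting (3.4) into each, we obtain
$$\delta\,\|u\|^2-E(u)=\delta\,\phi(1)^2\int_{\mathcal F_0}Z\,y^{-3/2}\,dx\,dy+\sum_mA_m\,I(m)\ >\ 0\ .\tag{3.5}$$
Here every term of the sum is nonnegative by (3.3), and the integral is positive because $g\ne0$.

Comparing (3.5) with (2.3), we see that $\Phi g$ is never orthogonal to $\mathcal H(1)$. In other words, the linear map
$$\mathcal H(\tfrac{35}{34})\to\mathcal H(1)\ ,\qquad g\mapsto\text{the orthogonal projection of }\Phi g\ ,$$
is injective. Its target is a finite-dimensional subspace of its source, so the two are equal. This proves the Proposition, once we have $\phi$.

### *3.1. The function $\phi$*

Consider the equation
$$s^2\psi''+\big(s^2+\tfrac s2\big)\psi'+\delta\,\psi=0\ ,\qquad s>0\ ,$$
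or equivalently
$$\big(s^{1/2}e^s\psi'\big)'=-\delta\,s^{-3/2}e^s\psi\ .\tag{3.6}$$
The substitution $\psi=s^{1/4+\nu}e^{-s}w$ turns it into Kummer's equation
$$sw''+(1+2\nu-s)\,w'-(\tfrac34+\nu)\,w=0\ .$$
We take for $w$ the solution [16]
$$U(\tfrac34+\nu,1+2\nu,s)=\frac1{\Gamma(\frac34+\nu)}\int_0^\infty e^{-sr}\,r^{\nu-1/4}\,(1+r)^{\nu-3/4}\,dr\ .$$
The integral shows that $\psi>0$, and that $\psi$ and $\psi'$ are $O(e^{-s})$ as $s\to\infty$. By (3.6), the function $s^{1/2}e^s\psi'$ is strictly decreasing.

We claim $\psi'(\kappa)>0$. Grant this for a moment. Since $\psi$ is positive and tends to 0, its derivative must vanish at some $\beta>\kappa$, and is negative beyond it. Then $\phi(y)=\psi(\beta y)$ satisfies (3.1) and (3.2).

To prove the claim, use the connection formula for $U$ and Kummer's transformation [16, §13.2] to write
$$\psi(s)=\sum_\pm\frac{\Gamma(\mp2\nu)}{\Gamma(\frac34\mp\nu)}\,s^{1/4\pm\nu}\,{}_1F_1(\tfrac14\pm\nu;1\pm2\nu;-s)\ .$$
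Differentiating, and applying Kummer's transformation again, gives
$$s\,e^s\,\psi'(s)=\sum_\pm\frac{\Gamma(\mp2\nu)}{\Gamma(\frac34\mp\nu)}\,(\tfrac14\pm\nu)\,s^{1/4\pm\nu}\,M_\pm(s)\ ,$$
where $M_\pm(s)={}_1F_1(-\frac14\pm\nu;1\pm2\nu;s)$. The two terms have opposite signs at $s=\kappa$, and the claim becomes
$$\kappa^{2\nu}\,\frac{M_+(\kappa)}{M_-(\kappa)}\ <\ \frac{1-4\nu}{1+4\nu}\cdot\frac{\Gamma(1+2\nu)}{\Gamma(1-2\nu)}\cdot\frac{\Gamma(\frac34-\nu)}{\Gamma(\frac34+\nu)}\ .\tag{3.7}$$

As $\kappa<0.0155$, three terms of each series $M_\pm$ are ample. With errors below $10^{-5}$,
$$\kappa^{2\nu}=0.63352\ ,\qquad M_+(\kappa)=0.99728\ ,\qquad M_-(\kappa)=0.99472\ ,$$
$$\log\frac{\Gamma(1+2\nu)}{\Gamma(1-2\nu)}=-0.12732\ ,\qquad\log\frac{\Gamma(\frac34-\nu)}{\Gamma(\frac34+\nu)}=0.11906\ .$$
Also $\frac{1-4\nu}{1+4\nu}=\frac{25}{39}$. So the left side of (3.7) is less than $0.6353$, and the right side is greater than $0.6356$. This completes the proof of the gap.

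### *3.2. The values below 1*

For completeness we recall the standard argument (cf. [7]). The numbers $\chi_a(it)$ are positive and $S$ is invertible, so as $t\to0^+$,
$$\sum_a\chi_a(it)\ \asymp\ \sum_a\chi_a(i/t)\ \asymp\ e^{\pi\tilde c/(12t)}\ .$$

The character of the universal Virasoro vertex operator algebra grows like $t^{3/2}e^{\pi/(12t)}$. So if $\tilde c<1$, the conformal vector must generate a proper quotient of it, that is, a $(p,p')$ minimal model. Each $\chi_a$ is then a finite sum of $(p,p')$ characters, all of which grow like $e^{\pi(1-6/pp')/(12t)}$. Hence $\tilde c=1-\frac6{pp'}$.

The minimal models realise these values, and the rank one lattice theories realise $\tilde c=1$. The Theorem is proved.

### *3.3. The supersymmetric gap*

The unitary $N=1$ minimal models accumulate at $c=\frac32$. We show that *no unitary rational $N=1$ superconformal theory has* $\frac32<c\le\frac32+\frac1{34}$. Here we require the even part of the superalgebra to be an RCFT, and all Neveu–Schwarz and Ramond modules to be unitary.

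Recall Weber's functions
$$\mathfrak f=q^{-1/48}\prod_{n\ge1}(1+q^{n-1/2}),\qquad\mathfrak f_1=q^{-1/48}\prod_{n\ge1}(1-q^{n-1/2}),\qquad\mathfrak f_2=\sqrt2\,q^{1/24}\prod_{n\ge1}(1+q^n)\ .$$
They are $\Gamma(48)$-invariant and have no zeros in $\mathbb H$.

Let $\chi$ be the Neveu–Schwarz vacuum character. It is a sum of characters of the even part, so $g=\chi/\mathfrak f$ is $\Gamma(N)$-invariant by Lemma 1. For $\gamma\in{\rm SL}_2(\mathbb Z)$, the function $\mathfrak f\circ\gamma$ is a multiple of $\mathfrak f$, $\mathfrak f_1$ or $\mathfrak f_2$. Correspondingly, $\chi\circ\gamma$ is a combination of Neveu–Schwarz characters, Neveu–Schwarz supercharacters, or Ramond characters [17].

In the first two cases $h\ge0$, so the exponents of $g\circ\gamma$ are at least $-(c-\frac12)/24$. In the third case $L_0-\frac c{24}=G_0^2\ge0$, so they are at least $-\frac1{24}$. Thus when $c>\frac32$ we have $g\in\mathcal H(c-\frac12)$. Its leading term shows $g\notin\mathcal H(1)$, and the Proposition gives $c-\frac12>\frac{35}{34}$.

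## 4. Closing remarks

It is natural to wonder whether the Galois symmetry was really needed. For any rational $t>0$, the three functions
$$\tfrac12(\mathfrak f^t+\mathfrak f_1^t)\ ,\qquad\tfrac12(\mathfrak f^t-\mathfrak f_1^t)\ ,\qquad\tfrac1{\sqrt2}\,\mathfrak f_2^t$$
transform with the $S$ matrix of the Ising model, and with a diagonal $T$ of finite order. They have $\tilde c=t/2$, which we can put anywhere in our gap. So the first two facts listed in §1 do not suffice.

What fails is (2.1). For $\ell\equiv1\pmod 8$, the automorphism $\sigma_\ell$ fixes this $S$. Then (2.1) demands $(\ell^2-1)\,t/48\in\mathbb Z$ for all such $\ell$ coprime to $N$, and this forces $t$ to be an integer. Lemma 2 does the same job when nothing is known about $S$.

The Proposition can be read as a stability statement for the Serre–Stark theorem. A weakly holomorphic congruence form of weight $\frac12$, none of whose ${\rm SL}_2(\mathbb Z)$-translates has a pole worse than $q^{-1/816}$, has no poles at all. It is therefore a combination of unary theta series.

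Our constant is presumably not the truth, but better eigenvalue bounds would hardly help. Selberg's conjecture, which allows $\nu\to0$ in (3.7), would only move $\frac{35}{34}\approx1.029$ to about $1.032$. It remains open whether $\frac{16}{15}$ is the next effective central charge, and whether $\frac87$ is the next unitary one. We never used the integrality of the coefficients $d_a(n)$ in proving the Proposition, and that is the obvious place to look for more. Irrational theories have no Galois symmetry, and about them we can say nothing.

Finally, why is $c=1$ special? A holomorphic form of weight $k$ has Laplace eigenvalue $\frac k2(1-\frac k2)$. At $k=\frac12$ this is isolated, uniformly in the level. At $k=1$, which corresponds to $c=2$, it reaches the edge $\frac14$ of the continuous spectrum. Beyond that, Riemann–Roch shows that $\mathcal H(t')\ne\mathcal H(t)$ whenever $t'>t>2$ and $N$ is large. So if the effective central charges of RCFTs really are well-ordered, then above 2 the reason must involve more than the congruence property.
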